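\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amscd,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem*{conc}{The Concentration Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\Ct}{\widetilde{\mathbb C}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Sa}{\mathbb S}
\newcommand{\J}{\mathcal J}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{Mating exponential maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mating joins two polynomials along their circles of external angles and, in favorable cases, produces a rational map. Here we take two exponential maps $e^z+\kappa$ with attracting cycles and join them along their circles of external addresses. We prove that collapsing the rays yields a meromorphic function if and only if the two maps do not lie in conjugate limbs, and that this function is unique up to affine conjugacy. This is the Rees--Shishikura--Tan theorem for hyperbolic exponential maps.
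\end{abstract}

\maketitle

\section{Introduction}

A recurring way to understand a dynamical system is to present it as two simpler systems joined along a common boundary. In holomorphic dynamics the prototype is the mating of polynomials, discovered by Douady and Hubbard \cite{Do}; see \cite{BEKM} for a survey. The basic theorem is due to Rees, Shishikura and Tan \cite{Re}\cite{Sh}\cite{Tan}: two post-critically finite quadratic polynomials have a rational mating exactly when they do not belong to conjugate limbs of the Mandelbrot set. It has been carried over to several classes of polynomials with infinite critical orbits \cite{AY}\cite{HT}\cite{YZ}. In this work we carry it over to maps of infinite degree.

\subsection{Statement of the main result}

The exponential maps $E(z)=e^z+\kappa$ are the transcendental counterpart of the quadratic polynomials. The functions $M\circ\exp$, with $M$ a M\"obius map, are the counterpart of the quadratic rational maps, and their dynamics and parameter spaces have been studied in detail \cite{DK}\cite{FK}\cite{CJK2}. The analogy raises the question of which pairs of exponential maps can be mated into such a function. We answer it for \emph{hyperbolic} exponential maps, that is, those with an attracting cycle.

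The Julia set of a hyperbolic exponential map consists of dynamic rays and their landing points. Each ray tends to infinity with an address. The addresses lie on a circle, which we identify with $\Sa=\R\cup\{\infty\}$ in such a way that the shift becomes
$$T(x)=\tan \pi x .$$
Adding $\Sa$ to the plane gives a closed disk, and $E$ extends by $T$ to all its points except $\infty$; see \S2 for details.

Let $E_i(z)=e^z+\kappa_i$, $i=1,2$, be hyperbolic, and let $H_1,H_2$ be the two closed disks. Identifying $x\in\partial H_1$ with $-x\in\partial H_2$ gives a sphere $\Sigma$ with equator $\Sa$. Since $T$ is odd, $E_1$ and $E_2$ combine into a map
$$F:\Sigma\setminus\{\infty\}\to\Sigma ,$$
the \emph{formal mating}. \emph{Ray equivalence} is the smallest equivalence relation on $\Sigma$ for which the closure of each ray lies in one class.

We say that a meromorphic function $f:\C\to\Ch$ is a \emph{geometric mating} of $E_1$ and $E_2$ if there is a continuous surjection $h:\Sigma\to\Ch$ with $h(\infty)=\infty$ such that
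\begin{itemize}
\item the fibers of $h$ are exactly the ray equivalence classes;
\item $h$ maps the union of the Fatou sets of $E_1$ and $E_2$ conformally onto the Fatou set of $f$;
\item the following diagram commutes.
\end{itemize}
$$
\begin{CD}
\Sigma\setminus\{\infty\} @>h>> \C\\
@VFVV @VVfV\\
\Sigma @>h>> \Ch
\end{CD}
$$

We say that $E_1$ and $E_2$ \emph{lie in conjugate limbs} if there are periodic addresses $x\ne y$ such that the rays of $E_1$ with addresses $x,y$ land at a common fixed point, and so do the rays of $E_2$ with addresses $-x,-y$. For quadratic polynomials, with angles in place of addresses, this is the usual condition.

\begin{main}
Two hyperbolic exponential maps have a geometric mating if and only if they do not lie in conjugate limbs. The mating $f$ is unique up to affine conjugacy, and has the form $M\circ\exp$ with two finite omitted values. Moreover, $h$ maps $\Sa$ onto the Julia set of $f$, and the number of points of $\Sa$ in a fiber is bounded.
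\end{main}

As far as we know, no criterion for mating two transcendental maps was available. Entire maps have recently been combined with Fuchsian groups \cite{DMP}, where the outcome is a correspondence. The proof for polynomials rests on Thurston's theorem \cite{DH}, whose estimates depend on the degree. Transcendental versions of that theorem are known for post-singularly finite exponential maps \cite{HSS} and entire maps \cite{vS}, and for certain maps with a small post-singular set \cite{Pr}. For post-singularly finite maps with two asymptotic values, realization has been reduced to bounded geometry along the Thurston iteration \cite{CJK1}. None of these results applies to $F$, which has poles and two infinite singular orbits. We therefore prove the realization statement that we need.

Parabolic and post-singularly finite exponential maps are not treated here. For the latter, some rays do not land \cite{R2}, so even the definition of the mating would have to be changed.

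\subsection{Examples of the mating}

A hyperbolic exponential map has an \emph{intermediate address} $s\in\Sa$, which records the position of the Fatou component containing $\kappa$. If the attracting cycle has period $m$, then $T^{m-1}(s)=\infty$. By Lemma~\ref{banana} below, if $E_1$ and $E_2$ lie in conjugate limbs, then their intermediate addresses satisfy
\begin{equation}\label{test}
s_1,s_2\in\R\quad\text{and}\quad |s_1+s_2|<1 .
\end{equation}

Suppose first that $E_2$ has an attracting fixed point. Then $s_2=\infty$, so $E_2$ can be mated with every hyperbolic $E_1$. If in addition $\kappa_1=\overline{\kappa_2}$, then $F$ commutes with the reflection in the equator. By uniqueness the Julia set of $f$ is a line, and we recover the classical maps $\lambda\tan z+c$ with $\lambda,c$ real.

Suppose next that both periods are two, so that $s_1,s_2\in\Z+\frac12$. If $s_1+s_2\ne0$, the mating exists by (\ref{test}). If $s_1=-s_2=k+\frac12$, the two addresses whose entries alternate between $k$ and $k+1$ show that the maps lie in conjugate limbs.

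Finally, adding $2\pi ik$ to $\kappa_2$ gives a conjugate map and adds $k$ to all entries of all addresses. Thus two conjugacy classes have infinitely many formal matings, indexed by $k\in\Z$. By (\ref{test}), all but finitely many of them are realized.

\subsection{Strategy of the proof}

The map $F$ is a universal covering of a twice punctured sphere, and it is holomorphic near a finite union $B$ of disks which trap the two singular orbits. The obstruction to realizing it is a \emph{Levy curve}, an essential curve in $\Sigma\setminus B$ which lifts to a homotopic curve. In \S3 we show that a Levy curve gives a closed loop of periodic rays, and that such a loop forces the maps into conjugate limbs. This is the counterpart of Tan's analysis of Levy cycles \cite{Tan}.

We then run the Thurston iteration in the Teichm\"uller space of $\Sigma\setminus B$, as in \cite{CT}\cite{ZJ} for rational maps. To replace the estimates of finite degree we use an idea of Hubbard, Schleicher and Shishikura \cite{HSS}: a rational quadratic differential which loses little mass under $\exp$ is concentrated on a few small disks. In \S4 we extend this to differentials which are holomorphic only outside $B$. In \S5 we follow the mass through a fixed number of steps and find a Levy curve whenever the iteration fails to contract by a definite factor.

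In \S6 we construct $h$ by the pullback argument of Rees and Shishikura \cite{Sh}. Each fiber of $h$ is connected and meets the equator in a finite set, and this identifies it with a ray class.

\tableofcontents

\section{The formal mating of exponential maps}

\subsection{Rays and itineraries}

We use the description of addresses in \cite[\S2]{RS}. A point $x\in\Sa$ whose $T$-orbit reaches $\infty$ is an \emph{intermediate address}. Any other point is an \emph{external address}; its entries are the integers nearest to $x,Tx,T^2x,\dots$. The map $T:\R\to\Sa$ is a universal covering. It expands the metric $dx/(1+x^2)$ by a factor at least $\pi$. In particular, the intermediate addresses form a countable dense set.

Let $E(z)=e^z+\kappa$ be hyperbolic. The plane has a compactification $\Ct=\C\cup\Sa$ homeomorphic to the closed disk \cite[\S2 and \S5]{R2}. Basic neighborhoods of $x\in\R$ lie to the right of a vertical line and between two rays with addresses on either side of $x$. A sequence in $\C$ tends to $\infty\in\Sa$ when it leaves every half-strip $\{\operatorname{Re}z\ge-R,\ |\operatorname{Im}z|\le R\}$. Since $E$ maps rays to rays, it extends by $T$ to a universal covering
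$$E:\Ct\setminus\{\infty\}\to\Ct\setminus\{\kappa\}.$$

The Fatou set of $E$ is the basin of the attracting cycle. Let $U_1,\dots,U_m$ be its periodic components, with $\kappa\in U_1$ and indices taken modulo $m$.

\begin{lem}\label{disks}
There are closed analytic Jordan disks $B_j,B_j^+\subset U_j$ with
$$\kappa\in\inte B_1,\qquad B_j\subset\inte B_j^+,\qquad E(B_j^+)\subset\inte B_{j+1}.$$
\end{lem}

\begin{proof}
Let $\mu$ be the multiplier, and let $\psi$ be the linearizing map at the periodic point in $U_1$, so that $E^m(\psi(w))=\psi(\mu w)$. The map $E^m:U_1\to U_1\setminus\{\kappa\}$ is a covering. So if $\psi$ is univalent on $\D(0,r)$ and omits $\kappa$ there, it extends univalently to $\D(0,r/|\mu|)$. It cannot extend to $\C$. Hence for some $r$ it is univalent near $\overline{\D(0,r)}$ and $\kappa\in\psi(\D(0,r))$. Choose $r=r_1<r_1^+<r_2<\dots<r_m^+<r/|\mu|$, all close to $r$. Let $B_j$ and $B_j^+$ be the images under $E^{j-1}\circ\psi$ of the closed disks of radii $r_j$ and $r_j^+$.
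\end{proof}

The domain $E^{-1}(\inte B_1)$ contains $B_m$ and a left half-plane. Let $L_m$ be the union of $B_m$ and an arc in this domain from $\partial B_m$ to $\infty$. For $j=m-1,\dots,1$, let $L_j$ be the component of $E^{-1}(L_{j+1})$ containing $B_j$. Each $L_j$ is a disk with a tail, and lies in $U_j$ except for the end of the tail, which is an intermediate address. The end of $L_1$ is the address $s$ of \S1.2. The $L_j$ are pairwise disjoint, and $L=\bigcup L_j$ satisfies $E(L\setminus\{\infty\})\subset L$.

The components of $E^{-1}(\Ct\setminus L_1)$ are called \emph{sectors}. Each is mapped homeomorphically onto $\Ct\setminus L_1$. Let $\J$ be the union of the Julia set of $E$ and the set of external addresses. Every point of $\J$ has an \emph{itinerary}, the sequence of sectors visited by its orbit. The itinerary is constant on connected subsets of $\J$. We need the following known facts; see \cite{BD}\cite{SZ}, \cite[Theorem 9.1, Proposition 9.2]{R1} and \cite[\S3]{RS}.

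\begin{thm}\label{rays}
Let $E$ be a hyperbolic exponential map.
\begin{enumerate}
\item There is one dynamic ray for each exponentially bounded address $x$, and it lands in $\C$. Its closure $R(x)$ in $\Ct$ is an arc ending at $x$, which $E$ maps homeomorphically onto $R(Tx)$. Two such arcs have at most their landing point in common. The Julia set is the union of the sets $R(x)\cap\C$.
\item Two rays land at the same point if and only if they have the same itinerary.
\item Only finitely many rays land at the landing point of a periodic ray.
\end{enumerate}
\end{thm}

Exponential boundedness is a growth condition on the entries. It does not depend on $E$, it is invariant under $x\mapsto-x$, and it holds for periodic addresses.

\subsection{The map $F$}

We label the equator of $\Sigma$ by the coordinate of $\partial H_1$. Write $a\in H_1$ and $b\in H_2$ for the two omitted values. Then
$$F:\Sigma\setminus\{\infty\}\to\Sigma\setminus\{a,b\}$$
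is a universal covering which preserves the hemispheres and the equator. We write $\J_i$ and $R_i(x)$ for the objects belonging to $E_i$.

Let $B$ and $B^+$ be the unions of the disks of Lemma~\ref{disks} in both hemispheres, and let $n\ge2$ be the number of components of $B$. Then $F(B^+)\subset\inte B$, different components of $B$ are mapped into different components, and $a,b$ lie in different components.

For $X\subset\Sigma$ let $|X|$ be the length of $X\cap\Sa$ in the metric $dx/(1+x^2)$. Then
\begin{equation}\label{expand}
|F(X)|\ge\pi|X|\quad\text{whenever $F$ is injective on $X$.}
\end{equation}

\begin{defi}
A \emph{Levy curve} is a simple closed curve $C$ in $\Sigma\setminus B$, not contractible there, such that some iterate $F^p$, $p\ge1$, maps a curve $C'$ homotopic to $C$ in $\Sigma\setminus B$ homeomorphically onto $C$.
\end{defi}

Since $F^p$ is a covering over $\Sigma\setminus B$, this depends only on the isotopy class of $C$.

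\section{Ray structure for the formal mating}

For an exponentially bounded address $x$, the \emph{edge} $e(x)=R_1(x)\cup R_2(-x)$ is an arc which crosses the equator once. Its endpoints are its \emph{vertices}. A \emph{ray graph} is a finite union of edges with periodic addresses. It is \emph{invariant} if $T$ permutes these addresses; $F$ then maps it homeomorphically onto itself. A \emph{loop} is a Jordan curve in a ray graph. The goal of this section is the following.

\begin{prop}\label{nolevy}
If $F$ has a Levy curve, then $E_1$ and $E_2$ lie in conjugate limbs.
\end{prop}

It follows from Lemmas~\ref{levyloop}, \ref{connected} and \ref{banana}, applied in this order.

\subsection{From Levy curves to loops}

\begin{lem}\label{levyloop}
If $F$ has a Levy curve, then there is a loop.
\end{lem}

\begin{proof}
Let $C$, $C'$ and $p$ be as in the definition, with $C$ transverse to $\Sa$ and meeting it in the least possible number of points. We give $\inte H_i\setminus B$ its hyperbolic metric. By the Schwarz lemma, lifting by $E_i^p$ strictly shortens non-constant paths.

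Suppose that $C\subset\inte H_i$. Then $C'\subset\inte H_i$. The two curves are homotopic in $H_i\setminus B$, because this set is a retract of $\Sigma\setminus B$. The curve $C$ has a closed lift, so it does not surround $\kappa_i$. Hence it is not homotopic to the cusp, and its class contains a closed geodesic. This geodesic lifts to a shorter curve in the same class, which is absurd. So $C$ meets $\Sa$.

The curve $C'$ meets $\Sa$ as often as $C$ does. Both are in minimal position, so there is an isotopy $C_t:C\to\Sigma\setminus B$, $0\le t\le1$, from the inclusion to a parametrization of $C'$, with $C_t^{-1}(H_i)$ independent of $t$ \cite[Chapters 1--2]{FM}. The homeomorphism $F^p\circ C_1$ of $C$ permutes $C\cap\Sa$. After lifting the isotopy several times, replacing $p$ by a multiple and reparametrizing, we may assume that this homeomorphism is the identity. Further lifting defines $C_t$ for all $t\ge0$, with
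$$F^p\circ C_{t+1}=C_t.$$

Let $y\in C\cap\Sa$. Since $T$ expands, the path $t\mapsto C_t(y)$ converges to a point $x(y)\in\Sa$. Its part over $[1,\infty]$ is a lift of the whole path under the covering $T^p$. Hence $T^p(x(y))=x(y)$.

Let $\alpha$ be an arc of $C\cap H_i$, with endpoints $y,y'$. Prolong it by the two paths just described, and then by the rays in $H_i$ ending at $x(y)$ and $x(y')$. We get a path in $H_i\setminus B$ between two landing points. It has a lift under $F^p$ which is homotopic to it with fixed endpoints; the homotopy is given by $C_t$. The geodesic in this class would lift to a shorter path, so the class is trivial. Thus $e(x(y))$ and $e(x(y'))$ have the same vertex in $H_i$. Moreover $x(y)\ne x(y')$. Otherwise $\alpha$ would be homotopic into $\Sa$ within $H_i\setminus B$, contrary to minimality.

Going around $C$ we obtain a closed edge path in which consecutive edges are distinct. Its image contains a loop.
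\end{proof}

\subsection{From loops to a connected invariant graph}

A \emph{face} of a connected ray graph is a component of its complement. Faces are open disks, and $|U|>0$ for every face $U$, since the edges cross the equator.

Suppose that a face $V$ contains $a$ and $b$. Then $D=\Sigma\setminus V$ lies in a closed Jordan disk which omits $a$ and $b$. Hence each component of $F^{-1}(D)$ is mapped homeomorphically onto $D$, and the inverse map extends to a homeomorphism of $\Sigma$. We call these components the \emph{lifts} of $D$. They omit $\infty$ and have connected complements.

\begin{lem}\label{faces}
Let $K$ be a component of an invariant ray graph, and let $W$ be the face of $K$ containing $\infty$. Then $a$ and $b$ lie in the same face $V$ of $F(K)$, and $F$ maps $\Sigma\setminus W$ homeomorphically onto $\Sigma\setminus V$.
\end{lem}

\begin{proof}
Every closed curve in $F(K)$ is the image of a closed curve in $\Sigma\setminus\{\infty\}$, so it is contractible in $\Sigma\setminus\{a,b\}$. Thus $F(K)$ does not separate $a$ from $b$. The lift of $\Sigma\setminus V$ which contains $K$ has its boundary in $K$. Its complement is therefore a face of $K$, and this face contains $\infty$.
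\end{proof}

\begin{lem}\label{connected}
If there is a loop, then some connected invariant ray graph contains a loop.
\end{lem}

\begin{proof}
Let $\Gamma$ be the union of the forward images of a loop. It is an invariant ray graph, and each of its components has at least two faces. Among all faces of all components, choose $V$ with $|V|$ minimal. By Lemma~\ref{faces} and (\ref{expand}), $V$ contains $a$ and $b$.

The face $V$ is disjoint from $\Gamma$. Indeed, a component of $\Gamma$ inside $V$ would have one face containing $\Sigma\setminus V$, and another face compactly contained in $V$, contrary to minimality. Also $\infty\notin V$. Otherwise $a,b,\infty$ would lie in a common face of every component. Then $F$ would permute the remaining faces homeomorphically, contrary to (\ref{expand}).

Put $D=\Sigma\setminus V$. Since $F(\Gamma)\subset D$, each component of $\Gamma$ lies in a lift of $D$, together with all its faces which omit $\infty$. In particular $V$ lies in a lift $D_0$. Let $g:D\to D_0$ be the inverse of $F$, extended to a homeomorphism of $\Sigma$. Thus $g(V)=\Sigma\setminus D_0$.

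Put $V_1=V$, and $V_{j+1}=F(V_j)$ as long as $V_j\subset D_0$. These sets are faces, so by (\ref{expand}) there is a first $m\ge2$ with $V_m\not\subset D_0$. We have $V_j=g(V_{j+1})$ for $j<m$, and $V_j\cap V_1=\emptyset$ for $j\ge2$. Hence $V_1,\dots,V_m$ are pairwise disjoint. Let
$$Z=D_0\setminus(V_1\cup\dots\cup V_m).$$
We claim that there is a continuum $Z_*\subset Z$ such that
\begin{equation}\label{Zstar}
F(Z_*)\subset Z_*,\qquad Z_*\cap\Sa\text{ is finite},\qquad Z_*\text{ separates $V$ from $\infty$}.
\end{equation}
Let $D'$ be the lift of $D$ containing the component of $\Gamma$ of which $V_m$ is a face.

\textbf{Case 1.} $\infty\in V_m$. Then $V_m\supset\Sigma\setminus D'$. As $V_m$ omits $V_1\subset D_0$, we get $D'=D_0$. So $Z$ is the complement in $\Sigma$ of the disjoint open disks $V_1,\dots,V_m$, and is a continuum. The map $F$ is injective on $Z$, and
$$F(Z)\subset D\setminus(V_2\cup\dots\cup V_m)=Z.$$
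By (\ref{expand}), $|Z|=0$. The set $Z\cap\Sa$ has finitely many components, so it is finite. We take $Z_*=Z$.

\textbf{Case 2.} $\infty\notin V_m$. Then $V_m\subset D'$, so $D'\ne D_0$ and $V_m\subset\Sigma\setminus D_0$. Now $Z$ is the complement of the disjoint open disks $V_1,\dots,V_{m-1}$ and $\Sigma\setminus D_0$. It is a continuum in $D$, and $g(Z)\subset Z$. Put $Z_k=g^k(Z)$ and $Z_*=\bigcap Z_k$. Then $Z_*$ is a continuum and $F(Z_*)\subset Z_*$.

If $V_1,\dots,V_m$ lie in different components of $\Sigma\setminus Z_k$, then their images $\Sigma\setminus D_0,V_1,\dots,V_{m-1}$ under $g$ lie in different components of $\Sigma\setminus Z_{k+1}$. By induction every $Z_k$ separates $V$ from $\infty$, and hence so does $Z_*$. The sets $Z_k\cap\Sa=g^k(Z\cap\Sa)$ have a fixed number of components, and their lengths tend to zero. So $Z_*\cap\Sa$ is finite. This proves (\ref{Zstar}).

The face $V$ contains the disks $B_1$ of both hemispheres, and the orbits in $Z_*$ avoid $V$ and $\infty$. Therefore $Z_*\subset\J_1\cup\J_2$. The finite set $\Xi=Z_*\cap\Sa$ is not empty, because the equator joins $V$ to $\infty$. It is permuted by $T$, because $F$ is injective on $Z_*$. Let $K$ be the invariant ray graph with addresses $\Xi$.

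Every component of $Z_*\cap H_i$ contains a point of $\Xi$ and has a constant itinerary. By Theorem~\ref{rays}, it lies in the finite union of the closed rays landing at one vertex of $K$. So $Z_*$ is contained in the union of $K$ and finitely many arcs, each attached to a vertex of $K$ at one end and otherwise disjoint from $K$ and from the others. Since $Z_*$ is connected and meets every edge of $K$, the graph $K$ is connected. Since $Z_*$ separates $a$ from $\infty$, the graph $K$ is not a tree.
\end{proof}

\subsection{The connected case}

\begin{lem}\label{banana}
Let $K$ be a connected invariant ray graph which contains a loop. Then $K$ has exactly two vertices, the maps $E_1,E_2$ lie in conjugate limbs, and (\ref{test}) holds.
\end{lem}

\begin{proof}
Let $q\ge2$ be the number of faces, and let $V$ and $W$ be as in Lemma~\ref{faces}. The map $F$ induces an orientation-preserving automorphism of the cell decomposition of $\Sigma$ given by $K$. This automorphism takes $W$ to $V$ and acts on the other faces as $F$ does. By (\ref{expand}), every cycle of faces contains $W$. So there is a single cycle, $V\ne W$, and $F^{q-1}:V\to W$ is a homeomorphism.

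The automorphism is realized by a homeomorphism of finite order, hence by a topological rotation. No face is preserved, so the two poles lie in $K$. The $q$-th power of the rotation has a fixed point in every face and is therefore the identity. Thus $T^q$ fixes all addresses of $K$.

We next show that a component $I$ of $\Sa\setminus K$ which omits $\infty$ has Euclidean length less than $1$. Otherwise $I$ contains points $p_1,p_2$ with $T(p_1)=s_1$ and $T(p_2)=-s_2$. In each hemisphere, lift an arc of $L_1$ joining the equator to the omitted value. This gives arcs in $H_1$ and $H_2$, from $p_1$ and $p_2$ to $\infty$, whose interiors lie in the Fatou sets. Together with the segment between $p_1$ and $p_2$ they form a Jordan curve. This curve avoids $K$ and separates the endpoints of $I$, which contradicts the connectedness of $K$.

Suppose that such a component $I=(x,y)$ lies in $W$. Then $I=F^{q-1}(I')$ for a component $I'$ in $V$. As $T^q$ fixes the addresses of $K$, the arc $I'$ runs from $Tx$ to $Ty$ in the positive direction. Since $y-x<1$, the map $T$ takes $I$ homeomorphically onto $I'$. Then $T^q$ is a homeomorphism of $I$, contrary to (\ref{expand}).

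So $W$, and hence every face, contains exactly one component of $\Sa\setminus K$. Thus $K$ has $q$ edges, and by Euler's formula it has two vertices. They lie in different hemispheres, so both are fixed. This means that the maps lie in conjugate limbs. Finally, the two sets $L_1$ avoid $K$ and contain $a$ and $b$ respectively. So $s_1$ and $-s_2$ lie in $V\cap\Sa$, which is a real interval of length less than $1$.
\end{proof}

Conversely, if the maps lie in conjugate limbs, the forward orbit of $e(x)\cup e(y)$ satisfies the hypothesis of Lemma~\ref{banana}. This justifies (\ref{test}) as stated in \S1.2.

\section{The Concentration Lemma}

For a measurable quadratic differential $q$ we write $\|q\|=\int|q|$, and we regard $|q|$ as a measure. The push-forward $\exp_*$ does not increase this norm. We will prove the following.

\begin{conc}
For every $\epsilon>0$ there is $\delta>0$ with the following property. Let $\phi:\Sigma\to\Ch$ be a homeomorphism which is holomorphic on $\inte B^+$, with $\phi(\infty)=\infty$. Let $q$ be a holomorphic quadratic differential on $\Ch\setminus\phi(B)$ with $\|q\|=1$, and let $q'$ be its restriction to a measurable subset of $\C\setminus\phi(B^+)$. If
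$$\|\exp_*q'\|\ge1-\delta,$$
then there are $2n$ Euclidean disks of radius $\epsilon$ which carry all but $\epsilon$ of the measure $|q|$.
\end{conc}

\subsection{Rational differentials}

The next lemma is essentially due to Hubbard, Schleicher and Shishikura \cite{HSS}. We include a proof of the form that we use.

\begin{lem}\label{rational}
For all $N$ and $\epsilon>0$ there is $\delta>0$ with the following property. If $q$ is a rational quadratic differential with at most $N$ poles, $\|q\|=1$ and $\|\exp_*q\|\ge1-\delta$, then the $\epsilon$-neighborhood of the set of finite poles carries all but $\epsilon$ of $|q|$.
\end{lem}

\begin{proof}
We write $q=q(z)\,dz^2$. For $t\in2\pi i\Z$ put
$$\ell(X,t)=\int_X\big(|q(z)|+|q(z+t)|-|q(z)+q(z+t)|\big).$$
If the sets $X_i$ and $X_i+t_i$ are all pairwise disjoint, the triangle inequality in the fibers of $\exp$ gives
\begin{equation}\label{loss}
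\sum_i\ell(X_i,t_i)\le\|q\|-\|\exp_*q\| .
\end{equation}
Let $q_k$ satisfy the hypotheses with $\delta_k\to0$. It suffices to show that the mass of $q_k$ outside the $\epsilon$-neighborhood of its finite poles tends to zero.

Call $\D(z,r)$ \emph{admissible} for $q_k$ if $r\ge\epsilon/8$ and $\D(z,2r)$ contains no pole. We claim that the masses of admissible disks tend to zero uniformly. Let $\D(z_k,r_k)$ be admissible, and put $t_k=2\pi i\lceil r_k\rceil$. Along a subsequence, $t_k/r_k\to t\in\C\setminus\{0\}$, and the functions $r_k^2q_k(z_k+r_k\zeta)$ converge to an integrable rational function $q_\infty$. The convergence is locally uniform off a finite set, and uniform on the unit disk. By (\ref{loss}),
$$|q_\infty(\zeta)|+|q_\infty(\zeta+t)|=|q_\infty(\zeta)+q_\infty(\zeta+t)| .$$
If $q_\infty\not\equiv0$, the function $q_\infty(\zeta+t)/q_\infty(\zeta)$ is real, hence constant, hence equal to its value $1$ at infinity. Then $q_\infty$ is periodic, so it is a non-zero constant, which is not integrable. Thus $q_\infty\equiv0$, and the claim follows.

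Let $Z_k$ be the set of finite zeros and poles of $q_k$. It has at most $2N$ points. Fix a constant $\Lambda$, large in terms of $N$. Let $z$ be at distance at least $\epsilon$ from the poles. Let $p$ be a nearest point of $Z_k$, and $d=|z-p|$. The points $z$ with $d<\epsilon/4$ are covered by boundedly many admissible disks. So are those for which $d\ge\epsilon/4$ and some $w\in Z_k$ satisfies $d/\Lambda\le|w-p|\le\Lambda d$. The remaining points lie in boundedly many annuli
$$A=\{r\le|z-p|\le R\},\qquad \epsilon/4\le r<R\le\infty,$$
such that $\{r/\Lambda<|z-p|<\Lambda R\}$ avoids $Z_k$. On such an annulus
$$q_k(z)=c\,(z-p)^m\,\big(1+O(N/\Lambda)\big)$$
for some constant $c$ and integer $m$.

Cut $A$ into dyadic annuli $\{\rho\le|z-p|\le2\rho\}$ and at most one thinner annulus. By the claim, their masses tend to zero uniformly. If $m\ne-2$, the masses of the dyadic annuli are comparable to a geometric progression, so the mass of $A$ tends to zero.

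Let $m=-2$. Only boundedly many dyadic annuli have $\rho<100$. In each of the others take $X=\D(p+6\rho/5,\rho/50)$, and $t\in2\pi i\Z$ with $|t-i\rho/2|\le\pi$. The disks $X$ and $X+t$ are disjoint and lie in this annulus. For $z\in X$ the numbers $q_k(z)$ and $q_k(z+t)$ have comparable moduli, and their arguments differ by an angle between $1/2$ and $1$. So $\ell(X,t)$ is at least a fixed fraction of the mass of the dyadic annulus. By (\ref{loss}), these annuli have total mass $O(\delta_k)$.
\end{proof}

\subsection{Proof of the Concentration Lemma}

Since $\|q'\|\ge1-\delta$, we have $\|q-q'\|\le\delta$. In particular the mass of $q$ on $\phi(B^+\setminus B)$ is at most $\delta$.

Fix two points in each component of $B$. Fix also a function on $\Sigma$ with values in $[0,1]$, which is smooth on $\inte B^+$, vanishes near $B$, and equals $1$ outside a compact subset of $\inte B^+$. Transport these by $\phi$ to a set $P$ of $2n$ points and a smooth function $\chi$ on $\Ch$. Let $Q(P)$ be the space of rational quadratic differentials with at most simple poles, all in $P$. We claim that
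\begin{equation}\label{approx}
\dist_{L^1}\big(\chi q,\,Q(P)\big)\le C\delta ,
\end{equation}
with $C$ independent of $\phi$ and $q$.

By the Hahn--Banach theorem, it suffices to bound $|\int\mu\chi q|$ for Beltrami differentials $\mu$ with $|\mu|\le1$ which annihilate $Q(P)$. Such a $\mu$ equals $\bar\partial v$ for a continuous vector field $v$ on $\Ch$ vanishing on $P$. Hence
$$\Big|\int\mu\,\chi q\Big|=\Big|\int (v\,\bar\partial\chi)\,q\Big|\le\delta\,\sup|v\,\bar\partial\chi| .$$
The function $|v\,\bar\partial\chi|$ does not depend on the coordinate. To estimate it on one component of $\phi(B^+)$, move the two points of $P$ in this component to $0$ and $1$, and move a third point of $P$ to infinity. By Koebe's theorem, the restriction of $\phi$ to the interior of the component then belongs to a compact family of univalent functions. So on this component $\bar\partial\chi$ is uniformly bounded and has uniformly bounded support. A vector field with $|\bar\partial v|\le1$ which vanishes at $0,1,\infty$ is uniformly bounded on bounded sets. This proves (\ref{approx}).

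Thus there is $\tilde q\in Q(P)$ within $O(\delta)$ of both $q$ and $q'$, where these are extended by zero. Consequently $\|\tilde q\|=1+O(\delta)$ and $\|\exp_*\tilde q\|\ge1-O(\delta)$. It remains to apply Lemma~\ref{rational} to $\tilde q/\|\tilde q\|$, with $N=2n$ and $\epsilon/2$. \qed

\section{Contraction argument}

\subsection{The pullback map}

Fix an orientation-preserving homeomorphism $\phi_*:\Sigma\to\Ch$ which is holomorphic near $B$. Consider the maps $\xi\circ\phi_*$, with $\xi$ quasiconformal on $\Ch$ and conformal on $\inte\phi_*(B)$. Let $\mathcal T$ be the set of their classes modulo M\"obius maps and isotopy rel $B$. This is the Teichm\"uller space of the bordered surface $\Ch\setminus\phi_*(B)$. It is complete. Its metric is the length metric of a Finsler norm, dual to the $L^1$ norm on the integrable holomorphic quadratic differentials on $\Ch\setminus\phi(B)$ \cite{GL}. Every homeomorphism $\Sigma\to\Ch$ which is holomorphic near $B$ defines a point of $\mathcal T$, since its composition with $\phi_*^{-1}$ can be smoothed rel $\phi_*(B)$.

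Let $[\phi]\in\mathcal T$. Since $\phi\circ F$ is a universal covering of a twice punctured sphere, there are a homeomorphism $\psi:\Sigma\to\Ch$ with $\psi(\infty)=\infty$ and a M\"obius map $M$ such that
$$g=\phi\circ F\circ\psi^{-1}=M\circ\exp .$$
The map $\psi$ is holomorphic near $B^+$. Put $\sigma([\phi])=[\psi]$. The map $\sigma:\mathcal T\to\mathcal T$ acts on Beltrami differentials by $g^*$. So it is holomorphic and does not increase distances. Its coderivative takes $q$ to $g_*q'$, where $q'$ is the restriction of $q$ to
$$g^{-1}(\Ch\setminus\phi(B))\subset\C\setminus\psi(B^+).$$

\begin{lem}\label{contract}
Suppose that $F$ has no Levy curve, and let $N=2n+2$. For every $d>0$ there is $\delta>0$ such that
$$\dist(\tau,\sigma(\tau))\le d\quad\Longrightarrow\quad\|D_\tau\sigma^N\|\le1-\delta .$$
\end{lem}

\begin{proof}
We use the following consequence of Teichm\"uller's modulus theorem. If an annulus of modulus at least $m$ separates a continuum $Q\subset\C$ from a set $X\ni\infty$, then
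\begin{equation}\label{teich}
\dist(Q,X)\ge\beta(m)\diam Q ,
\end{equation}
where $\beta(m)>0$, and $\beta(m)\to\infty$ as $m\to\infty$. We will choose a large $\Lambda$, then a small $\epsilon$, then a small $\delta$. Assuming $\|D_\tau\sigma^N\|>1-\delta$, we construct a Levy curve.

\textbf{Step 1. Following the mass.}
Let $\phi_N$ represent $\tau$. For $j<N$ let $\phi_j$ be the pullback of $\phi_{j+1}$, and put
$$g_j=\phi_{j+1}\circ F\circ\phi_j^{-1},\qquad G_j=g_{j-1}\circ\dots\circ g_0,\qquad G_0=\mathrm{id}.$$
There is a differential $q_0$ on $\Ch\setminus\phi_0(B)$ of norm $1$ whose successive images $q_1,\dots,q_N$ under the coderivatives have norms greater than $1-\delta$. Put $m_j=|q_j|$. Then $(G_j)_*m_0\ge m_j$, and the difference has mass less than $\delta$.

For $j<N$ we have $m_j(\phi_j(B^+))\le\delta$. By the Concentration Lemma, $2n$ disks of radius $\epsilon$ carry all but $\epsilon$ of $m_j$. We may assume that $N(\epsilon+2\delta)\le1/2$. Then we can select one disk $\D(w_j,\epsilon)$ for each $j<N$ so that the set
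$$\Omega=\{z: G_j(z)\in\D(w_j,\epsilon)\setminus\phi_j(B^+)\ \text{ for }0\le j<N\}$$
has $m_0(\Omega)\ge c=(2n)^{-N}/2$. For $\delta<c/2$ it follows that
\begin{equation}\label{mass}
m_j(G_j(\Omega))\ge c/2\qquad(0\le j<N).
\end{equation}

Up to M\"obius maps, the restriction of $g_j$ to $\D(w_j,1)$ is the restriction of $\exp$ to the unit disk. So it extends to a homeomorphism $\psi_j$ of $\Ch$ whose dilatation is bounded by an absolute constant. Put $\Psi_j=\psi_{j-1}\circ\dots\circ\psi_0$. These maps are $K$-quasiconformal with $K=K(n)$. For $0\le j<N$ let
$$O_j=\Psi_j^{-1}\big(\Ch\setminus\D(w_j,1)\big).$$
Outside $O_j$ we have $\Psi_{j+1}=g_j\circ\Psi_j$. In particular $\Psi_j=G_j$ on $\Omega$. The set $\Psi_{j+1}(O_j)$ contains $\phi_{j+1}(a)$ and $\phi_{j+1}(b)$, since $g_j$ omits these values.

\textbf{Step 2. An annulus avoiding the sets $O_j$.}
On the domain of the maps $\Psi_j$, we now use a M\"obius coordinate in which some point of $\Omega$ is at infinity. An annulus of modulus at least $(2\pi K)^{-1}\log(1/\epsilon)$ separates $O_j$ from $\Omega$. By (\ref{teich}), for $\epsilon$ small,
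\begin{equation}\label{far}
\dist(O_j,\Omega)>(2\Lambda)^{N+1}\diam O_j .
\end{equation}

Take $z_0\in O_0$ and start with $\rho=\diam O_0$. If some $O_j$ meets $\D(z_0,\Lambda\rho)$ but is not contained in $\overline{\D(z_0,\rho)}$, replace $\rho$ by $\Lambda\rho+\diam O_j$, and repeat. This stops after at most $N$ steps. Put $\Delta=\overline{\D(z_0,\rho)}$. Then $O_0\subset\Delta$, and each $O_j$ lies either in $\Delta$ or outside $\D(z_0,\Lambda\rho)$. The largest $O_j$ in $\Delta$ satisfies $\rho\le(2\Lambda)^N\diam O_j$. By (\ref{far}), $\Omega$ lies outside $\D(z_0,\Lambda\rho)$.

\textbf{Step 3. An annulus avoiding the disks.}
For $1\le j<N$, call the components of $\Psi_j^{-1}(\phi_j(B))$ the \emph{disks of level $j$}. We claim that $\Delta$ meets at least two disks of each level. If $O_{j-1}\subset\Delta$, then $\Delta$ meets the disks of level $j$ corresponding to $a$ and $b$. This applies to $j=1$. Otherwise $\Psi_j=g_{j-1}\circ\Psi_{j-1}$ on $\Delta$. The claim then follows from the claim for level $j-1$, because $F$ maps different components of $B$ into different components.

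Let $Q$ be a disk of level $j$. The corresponding component of $\inte B^+\setminus B$ gives an annulus of definite modulus which separates $Q$ from $\Omega$ and from the other disks of level $j$. One of those disks meets $\Delta$. So (\ref{teich}) gives
$$\diam Q\le C\,(\dist(z_0,Q)+\rho),$$
with $C$ depending only on $B$ and $B^+$. Thus the values of $\log|z-z_0|$ on $Q\setminus\Delta$ lie in an interval of bounded length. There are fewer than $nN$ disks in all. Hence $\{\rho<|z-z_0|<\Lambda\rho\}$ contains a concentric round annulus $A$ which avoids all of them, and $\operatorname{mod}A\to\infty$ as $\Lambda\to\infty$.

\textbf{Step 4. The Levy curve.}
For $1\le j<N$ put $A_j=\Psi_j(A)\subset\Ch\setminus\phi_j(B)$. Since $A$ avoids every $O_i$, these annuli are conformal copies of $A$, and $g_j:A_j\to A_{j+1}$ is a conformal isomorphism for $j\le N-2$.

One complementary component of $A_j$ contains $\Psi_j(\Delta)$, so it meets $\phi_j(B)$. The other one, say $X$, contains $G_j(\Omega)$. Suppose that $X$ avoids $\phi_j(B)$. Then $q_j$ is holomorphic on the disk $A_j\cup X$. A Riemann map of this disk centered at a point of $X$ sends $X$ into $\D(0,r)$, where $r\to0$ as $\operatorname{mod}A\to\infty$. By subharmonicity $m_j(X)\le r^2$, which contradicts (\ref{mass}) for large $\Lambda$. Therefore $A_j$ is not contractible in $\Ch\setminus\phi_j(B)$.

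Let $\gamma_j\subset\Sigma\setminus B$ be the preimage under $\phi_j$ of the core curve of $A_j$. Then $F$ maps $\gamma_j$ homeomorphically onto $\gamma_{j+1}$. Since $\dist([\phi_j],[\phi_1])\le Nd$, the geodesic of $\Ch\setminus\phi_1(B)$ homotopic to $\phi_1(\gamma_j)$ has length at most $\pi e^{2Nd}/\operatorname{mod}A$. For large $\Lambda$, the collar lemma shows that any two of these geodesics are equal or disjoint. A sphere with $n$ holes has at most $2n$ disjoint simple closed geodesics, while there are $2n+1$ curves $\gamma_j$. So $\gamma_i$ and $\gamma_j$ are homotopic for some $i<j$, and $\gamma_j$ is a Levy curve.
\end{proof}

\subsection{The fixed point}

\begin{prop}\label{realize}
Suppose that $F$ has no Levy curve. Then there are a function $f=M\circ\exp$ and homeomorphisms $h_0,h_1:\Sigma\to\Ch$ with $f\circ h_1=h_0\circ F$, which fix $\infty$, are holomorphic near $B^+$, and are isotopic rel $B^+\cup\{\infty\}$.
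\end{prop}

\begin{proof}
Join a point of $\mathcal T$ to its image by a path of finite length $d$. Every point $\tau$ of this path and of its forward images satisfies $\dist(\tau,\sigma(\tau))\le d$. By Lemma~\ref{contract}, the lengths of the images decrease geometrically. Hence $\sigma$ has a fixed point. This gives homeomorphisms $\phi,\psi$, isotopic rel $B$, with $\psi(\infty)=\infty$ and
$$f=\phi\circ F\circ\psi^{-1}=M\circ\exp.$$

Push the point $\phi(\infty)$ along its track in this isotopy. This changes $\phi$, by an isotopy rel $B$, into a map isotopic to $\psi$ rel $B\cup\{\infty\}$. The corresponding change of the lift $\psi$ is an isotopy rel $F^{-1}(B)\cup\{\infty\}$. So we may assume that $\phi$ and $\psi$ are isotopic rel $B\cup\{\infty\}$. Put $h_0=\psi$, and let $h_1$ be the end of the lift of this isotopy which starts at $\psi$. Since $B^+\subset F^{-1}(\inte B)$, these maps have the required properties.
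\end{proof}

\section{The Proof of the Main Theorem}

\subsection{The semi-conjugacy}

Suppose that $E_1$ and $E_2$ do not lie in conjugate limbs. By Propositions~\ref{nolevy} and \ref{realize} we obtain $f$, $h_0$ and $h_1$. The omitted values $h_0(a)$ and $h_0(b)$ of $f$ are finite.

Give $Y=\Ch\setminus h_0(B)$ its hyperbolic metric. The map $f:f^{-1}(Y)\to Y$ is a covering, and $f^{-1}(Y)\subset\C\setminus h_0(B^+)$ is relatively compact in $Y$. So lifting by $f$ multiplies the lengths of paths in $Y$ by at most a constant $\theta<1$. By the length of a homotopy class of paths we mean the length of its geodesic representative.

Lift the isotopy from $h_0$ to $h_1$ repeatedly. We obtain homeomorphisms $h_k$ fixing $\infty$, with $f\circ h_{k+1}=h_k\circ F$, and isotopies from $h_k$ to $h_{k+1}$. By compactness, the tracks of the points of $\Sigma\setminus B^+$ in the first isotopy have homotopy classes of length at most some constant $C$. In the $k$-th lifted isotopy, each track is either constant or a lift by $f^k$ of one of these tracks. So its class has length at most $C\theta^k$. The hyperbolic metric of $Y$ dominates a multiple of the spherical metric. Hence $h_k$ converges uniformly to a continuous surjection $h:\Sigma\to\Ch$. Being a uniform limit of homeomorphisms of the sphere, $h$ has connected fibers.

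Let $\mathcal F=\bigcup_kF^{-k}(\inte B)$ be the union of the two Fatou sets. On $F^{-k}(\inte B)$ we have $h=h_k$. So $h$ maps $\mathcal F$ conformally onto $\bigcup_kf^{-k}(\inte h_0(B))$ and conjugates $F$ to $f$ there. This image consists of two attracting basins of $f$.

For $x\notin\mathcal F$, concatenate the geodesic representatives of the successive tracks of $x$. We get a path $\eta(x)$ in $Y$ from $h_0(x)$ to $h(x)$, of length at most $C/(1-\theta)$. If $F^k(x)$ is defined, then by construction
\begin{equation}\label{track}
\text{the lift of $\eta(F^k(x))$ by $f^k$ which starts at $h_k(x)$ ends at $h(x)$.}
\end{equation}
Taking $k=1$, we see that $h(x)\in\C$ and $f(h(x))=h(F(x))$ for $x\ne\infty$. Thus $h^{-1}(\infty)=\{\infty\}$, and the diagram in \S1.1 commutes.

If $x\notin\mathcal F$, the orbit of $h(x)$ either reaches $\infty$ or stays in $f^{-1}(Y)$. In the latter case the derivatives along it grow exponentially. In both cases $h(x)$ lies in the Julia set of $f$. So $h(\mathcal F)$ is the Fatou set of $f$, and the fibers of $h$ over it are single points.

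\subsection{The fibers of $h$}

\begin{lem}\label{collapse}
The map $h$ is constant on every closed ray.
\end{lem}

\begin{proof}
Let $x,y$ lie on a closed ray in $H_i$. They have the same itinerary. Let $L\subset H_i$ be the set defined in \S2.1, and join $F^k(x)$ to $F^k(y)$ by a path $\alpha_k$ in $H_i\setminus L$. The lift of $\alpha_k$ starting at $F^{k-1}(x)$ stays in one sector, so it ends at $F^{k-1}(y)$. It again avoids $L$. By induction, a lift of $\alpha_k$ by $F^k$ joins $x$ to $y$. Hence a lift of $h_0(\alpha_k)$ by $f^k$ joins $h_k(x)$ to $h_k(y)$.

In each $L_j$ choose an arc from $\partial B_j$ to the equator. Cutting $H_i\setminus\inte B$ along these arcs gives a closed disk, which contains all the paths $\alpha_k$. Their endpoints lie outside $B^+$. By compactness, the classes of the paths $h_0(\alpha_k)$ in $Y$ have bounded length. So the distance from $h_k(x)$ to $h_k(y)$ is $O(\theta^k)$.
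\end{proof}

By Theorem~\ref{rays}, every point outside $\mathcal F$ lies on the equator or on a closed ray. Therefore $h(\Sa)$ is the Julia set of $f$.

\begin{lem}\label{finite}
The number of external addresses in a fiber of $h$ is bounded.
\end{lem}

\begin{proof}
For $y\in\R$ let $\hat\eta(y)$ be the path which follows $h_0(\R)$ from $h_0(0)$ to $h_0(y)$, and then follows $\eta(y)$. The classes of these paths in $Y$ have bounded length and a common initial point. So there is a number $N_0$ such that at most $N_0$ of these classes end at any given point.

Suppose that a fiber contains $N_0+1$ external addresses. For each $k$ there are two of them, $x\ne x'$, such that $\hat\eta(T^kx)$ and $\hat\eta(T^kx')$ are homotopic. Let $I$ be the real interval from $T^kx$ to $T^kx'$. Then $h_0(I)$ is homotopic to $\eta(T^kx)$ followed by the reverse of $\eta(T^kx')$. By (\ref{track}) and $h(x)=h(x')$, the lift of this path by $f^k$ which starts at $h_k(x)$ ends at $h_k(x')$. So a lift of $I$ by $T^k$ joins $x$ to $x'$. Its length is at most $\pi^{1-k}$, which is impossible for large $k$.
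\end{proof}

We can now identify the fibers over the Julia set. Suppose that a fiber contains an intermediate address. Since $h^{-1}(\infty)=\{\infty\}$, it consists of intermediate addresses. It is countable and connected, so it is a single point, and this point is a ray class.

Any other fiber over the Julia set lies in $\J_1\cup\J_2$. Put $e(x)=\{x\}$ if the address $x$ is not exponentially bounded. By Theorem~\ref{rays} and Lemma~\ref{collapse}, the fiber is the union of the sets $e(x)$ over the addresses $x$ which it contains. This union is finite by Lemma~\ref{finite}, and it is connected. So the fiber lies in one ray class. By Lemma~\ref{collapse} it is the whole class.

Thus $f$ is a geometric mating of $E_1$ and $E_2$, and the last assertion of the Main Theorem holds.

\subsection{Uniqueness}

Let $f'$ be any geometric mating, with semi-conjugacy $h'$. The maps $h$ and $h'$ have the same fibers. So $h'=\xi\circ h$, where $\xi$ is a homeomorphism of $\Ch$ which fixes $\infty$, conjugates $f$ to $f'$, and is conformal on the Fatou set of $f$.

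Choose a quasiconformal map $\xi_0$ isotopic to $\xi$ rel $h(B)\cup\{\infty\}$. Lifting the isotopy gives maps $\xi_k$ with $f'\circ\xi_{k+1}=\xi_k\circ f$. They have the same maximal dilatation as $\xi_0$, and $\xi_k=\xi$ on $f^{-k}(h(B))$. These sets exhaust the Fatou set, which is dense. Hence $\xi_k\to\xi$, and $\xi$ is quasiconformal.

The Julia set of $f$ is a nowhere dense compact subset of $Y$. Disks of a fixed hyperbolic radius centered on it can be pulled back univalently along every orbit, and the pullbacks shrink. By Koebe's theorem, no Julia point whose orbit avoids $\infty$ is a density point of the Julia set. So the Julia set has area zero, and $\xi$ is conformal. Since it fixes $\infty$, it is affine.

\subsection{Conjugate limbs}

Finally, suppose that $E_1$ and $E_2$ lie in conjugate limbs and that a geometric mating exists, with semi-conjugacy $h$. Then there is a loop $e(x)\cup e(y)$, which lies in a fiber $h^{-1}(w)$. Every other fiber is connected, so it lies on one side of the loop. Both sides contain such fibers, because both contain intermediate addresses. As $h$ is a quotient map, the two sides split $\Ch\setminus\{w\}$ into two disjoint non-empty open sets. This is impossible, and the Main Theorem is proved. \qed

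\end{document}
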